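\documentclass[12pt,leqno]{article}
\usepackage{amsmath,amssymb}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Dh}{\mathcal{D}}
\newcommand{\Nh}{\mathcal{N}}
\newcommand{\Rh}{\mathcal{R}}
\newcommand{\ep}{\mathfrak{p}}
\newcommand{\ddet}{\mathrm{det}}
\newcommand{\ddiv}{\mathrm{div}}
\newtheorem{theorem}{Theorem}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newenvironment{rem}{\medskip\noindent{\bf Remark} }{\medskip}
\newenvironment{claim}{\medskip\noindent{\bf Claim} \it}{\medskip}
\newenvironment{proof}{\noindent{\bf Proof} }{\hspace*{\fill}$\Box$\medskip}

\begin{document}
\title{A Kronecker theorem for Fuglede--Kadison determinants on the Heisenberg group}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We characterize the elements of the integral group ring of the discrete Heisenberg group whose Fuglede--Kadison determinant is one. Up to a cyclotomic central factor, they are those whose reduced norms at roots of unity form a finite set. For a given Newton polygon the primitive ones lie in finitely many families, and the determinants of all other primitive elements are bounded away from one. The criterion extends to modules and describes the algebraic actions of zero entropy and of completely positive entropy. As an application, for every knot the curvature of the colored Jones recursion at a root of unity of large prime order has the same spectral curve as its classical limit.
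\end{abstract}

\section{Introduction}

By Kronecker's theorem, an integer polynomial has Mahler measure one exactly when it is a product of cyclotomic polynomials and a signed monomial. The extension to several variables \cite{Bo}, \cite{Sm} underlies the description by Lind, Schmidt and Ward of the algebraic $\Z^d$-actions of zero entropy and of completely positive entropy \cite{LSW}. For a noncommutative amenable group the Fuglede--Kadison determinant takes the place of the Mahler measure, since its logarithm is the entropy of a principal algebraic action \cite{D1}, \cite{LT}. One would therefore like to know when this determinant equals one, and how close to one it can be otherwise \cite{Lu}.

We study these questions for the discrete Heisenberg group $\Gamma$, with generators $x,y$, a central generator $q$ and the relation $xy=qyx$. Deninger \cite{D2} and Lind and Schmidt \cite{LS} expressed $\log\ddet_{\Nh\Gamma}f$ as an integral of Ljapunov exponents. These exponents can vanish unexpectedly: $1+x+y$ and $x^2-yx-1$ have determinant one, although their commutative counterparts have Mahler measure greater than one. If $f$ is invertible in $\ell^1(\Gamma)$, the determinant is one only for units of $\Z\Gamma$, by a theorem of Chung and Li \cite{CL}. As far as we know, no characterization was available for general $f$.

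Our answer uses the finite dimensional representations of $\Gamma$. Let $\zeta$ be a root of unity of order $n$. In an $n$-dimensional irreducible representation with $q=\zeta$, the elements $X=x^n$ and $Y=y^n$ act by scalars, and the determinant of $f$ is a Laurent polynomial $N_\zeta f$ in $X,Y$. Thus $N_1f$ is the abelianization $\bar f$ of $f$. Call $f$ primitive if its coefficients in $\Z[q^{\pm1}]$ have no common factor. For such $f$ we prove in theorem \ref{kron} that
\begin{equation}\label{i1}
\ddet_{\Nh\Gamma}f=1\quad\Longleftrightarrow\quad\{N_\zeta f : \zeta\text{ a root of unity}\}\text{ is finite}.
\end{equation}
Both conditions are also equivalent to the identity
\begin{equation}\label{i2}
N_\zeta f=\bar f\qquad\text{whenever the order of $\zeta$ has no prime factor }\le2e^{1+2\rho^2},
\end{equation}
where $\rho$ is the radius of a disc about $0$ containing the Newton polygon of $f$ in $x,y$. For a monic $f\in\Z[x]$, the roots of $N_\zeta f$ are the $n$-th powers of the roots of $f$, and \eqref{i1} is Kronecker's theorem. In general the solutions are not built from binomials. At the end of the paper we exhibit one whose abelianization defines a curve with a component of genus one.

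Two further properties of cyclotomic polynomials persist, c.f. theorem \ref{gap}. The primitive elements of determinant one with support in a given polygon $\Delta$ form finitely many families, in which only the exponents of $q$ vary. For all other primitive $f$ supported in $\Delta$ we have
\begin{equation}\label{i3}
\log\ddet_{\Nh\Gamma}f\ge\varepsilon(\Delta)>0,
\end{equation}
with no restriction on the coefficients or on the degree in $q$. Our constant is not effective. Removing either primitivity or the dependence on $\Delta$ would solve Lehmer's problem, and we do not do this.

In theorem \ref{mod} we extend the criterion to all finitely generated $\Z\Gamma$-modules. In theorem \ref{seq} we show that \eqref{i2} holds, for large prime orders, for the minimal recursion of every $q$-holonomic sequence of subexponential size. This covers the colored Jones polynomials of all knots. Identities of this type between a curvature and a classical limit were found for particular $q$-difference equations from representation theory and enumerative geometry in \cite{EV} and \cite{KS}.

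The proof of \eqref{i1} combines a congruence with an estimate. The norms satisfy $N_\zeta f\equiv N_{\zeta^p}f$ modulo the $p$-part of $n$, so they stabilize as soon as they are bounded. Vanishing of the Ljapunov exponents only suggests a bound $e^{o(n)}$, and these exponents are discontinuous at rational frequencies. We show that they can nevertheless drop by at most $O(1/n)$ near a frequency of denominator $n$, which gives a bound independent of $n$. The tools are convexity in the imaginary part of the phase, as in Avila's work \cite{Av}, and dominant monomials, as in the theory of amoebas \cite{P}. For the converse we use Deninger's formula and the continuity theorem of Avila, Jitomirskaya and Sadel \cite{AJS}. We keep $X$ and $Y$ as variables throughout. Determinants in finite quotients of $\Gamma$ specialize them, and Kammeyer \cite{Ka} has shown that those need not approximate $\ddet_{\Nh\Gamma}f$.

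\section{Norms at roots of unity}

Set $\Lambda=\Z[q^{\pm1}]$, $S=\Lambda[y^{\pm1}]$ and $R=\Z\Gamma$. We write $m(P)$ for the logarithmic Mahler measure of a commutative Laurent polynomial, $\mu$ for the Haar probability measure on $S^1$, and $\varphi_n\in\Lambda$ for the $n$-th cyclotomic polynomial. An element $c\in\Lambda$ is called cyclotomic if $m(c)=0$, i.e. if it is $\pm q^k$ times a product of $\varphi_n$'s. ``Almost all roots of unity'' means all but finitely many.

Let $\Delta$ be the set of lattice points in a bounded convex polygon and put
\[
C=1+2\max_{w\in\Delta}|w|^2,\qquad B=e^C .
\]
We identify $F\in\C^\Delta$ with the expression $\sum_wF_wx^{w_1}y^{w_2}$ and set $\|F\|=\max|F_w|$. Leading coefficients refer to the lexicographic order on $\Z^2$. An element $f=\sum_wf_w(q)x^{w_1}y^{w_2}$ of $R$ supported in $\Delta$ gives vectors $f(\zeta)=(f_w(\zeta))\in\C^\Delta$. If $f$ is primitive, then $f(\zeta)\neq0$ for all $\zeta\in\C^\times$.

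Let $\zeta$ have order $n$. Define matrices $V,W$ on $\C^{\Z/n}$ by $(Vv)_j=v_{j+1}$ and $(Wv)_j=\zeta^jv_j$, so that $VW=\zeta WV$. The function
\[
N_\zeta F=\det\Big(\sum_wF_w(\xi V)^{w_1}(\eta W)^{w_2}\Big)
\]
is unchanged if $\xi$ or $\eta$ is multiplied by $\zeta$, as one sees by conjugating with $W$ or $V$. It is therefore a Laurent polynomial in $X=\xi^n$ and $Y=\eta^n$, again supported in $\Delta$. If $v$ is the leading coefficient of $F$, then $\pm v^n$ is that of $N_\zeta F$. The same holds after reduction modulo a prime of $\Z[\zeta]$, if $F$ has coefficients in $\Z[\zeta]$.

For $f\in R$ we put $N_\zeta f=N_\zeta(f(\zeta))$. This is multiplicative in $f$ and compatible with Galois conjugation. It is the reduced norm of $f$ in $R/\varphi_nR$, a free module of rank $n^2$ over its center $Z_\zeta=\Z[\zeta][X^{\pm1},Y^{\pm1}]$.

\begin{prop}\label{cong}
Let $\zeta$ have order $n$, and let $p$ be a prime such that $p^j$ exactly divides $n$, with $j\ge1$. For every $f\in R$ we have
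\[
N_\zeta f\equiv N_{\zeta^p}f\pmod{p^jZ_\zeta}.
\]
\end{prop}

\begin{proof}
Write $f=\sum_i\gamma_i$ with $\gamma_i\in\pm\Gamma$. Every word is uniquely a non-increasing product of Lyndon words. Hence $1-Tf$ is an ordered product in $R[[T]]$ of factors $1-T^{|\omega|}\gamma_\omega$, one for each Lyndon word $\omega$ in the indices $i$. This use of Lyndon words is due to \cite{RS}. It suffices to show that
\begin{equation}\label{mono}
N_\zeta(1-T\gamma)\equiv N_{\zeta^p}(1-T^p\gamma)\pmod{p^j}
\end{equation}
for $\gamma=\epsilon q^ex^ay^b$ with $\epsilon=\pm1$. Indeed, \eqref{mono} then holds with $f$ in place of $\gamma$, and we compare the coefficients of $T^n$. The resulting signs $(-1)^n$ and $(-1)^{n/p}$ differ only if $p^j=2$.

Put $k=\gcd(a,b,n)$ and $d=n/k$. The matrix of $\gamma$ has scalar $d$-th power and is conjugate to its multiple by a primitive $d$-th root of unity. Computing this scalar gives
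\[
N_\zeta(1-T\gamma)=(1-\delta u)^k,\qquad u=T^d\zeta^{ed}X^{a/k}Y^{b/k},\quad\delta=\epsilon^d(-1)^{(a/k)b(d-1)} .
\]
Let $k',d',u',\delta'$ be the corresponding data for the right hand side of \eqref{mono}.

If $p^j\nmid k$, then $k'=k$, $d'=d/p$ and $u'=u$. Moreover $\delta'=\delta$, unless $p=2$ and $d'$ is odd. In that case $2^{j-1}$ divides $k$, and $(1+u)^k\equiv(1-u)^k$ modulo $2^j$.

If $p^j\mid k$, then $k'=k/p$, $u'=u^p$ and $\delta'\equiv\delta$ modulo $p$. So $(1-\delta u)^p\equiv1-\delta'u'$ modulo $p$. Raising this to the power $k'$, a multiple of $p^{j-1}$, gives \eqref{mono}.
\end{proof}

\section{Determinants in the rotation algebras}

For $\zeta\in S^1$ let $\Rh_\zeta=L^\infty(S^1)\rtimes_\zeta\Z$. It is generated by unitaries $x,y$ with $xy=\zeta yx$, and its normalized trace $\tau$ vanishes on $x^ay^b$ for $(a,b)\ne0$. For $F\in\C^\Delta$ we set $m_\zeta(F)=\log\ddet_{\Rh_\zeta}F$. For $f\in R$ we set $m_\zeta(f)=m_\zeta(f(\zeta))$. By \cite{D2}, \S\,5,
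\[
m(f):=\log\ddet_{\Nh\Gamma}f=\int_{S^1}m_\zeta(f)\,d\mu(\zeta).
\]
On $S$ this is the logarithmic Mahler measure. If $\zeta$ has order $n$, then $\tau$ is the average over $\xi,\eta\in S^1$ of the normalized traces of the representations above. Hence
\begin{equation}\label{rat}
m_\zeta(F)=\tfrac1n\,m(N_\zeta F).
\end{equation}
For $s\in\C^2$ let $F^s$ be the vector with entries $F_we^{\langle w,s\rangle}$.

\begin{prop}\label{conv}
The function $m_\zeta(F)$ is upper semicontinuous in $(\zeta,F)$. For $F\neq0$ the function $s\mapsto m_\zeta(F^s)$ is convex on $\R^2$, and
\begin{equation}\label{two}
\log\|F\|-C\le m_\zeta(F)\le\log\|F\|+\log|\Delta| .
\end{equation}
\end{prop}

\begin{proof}
The function $\frac12\tau\log(F^*F+\varepsilon)$ is continuous in $(\zeta,F)$, by polynomial approximation of the logarithm. It decreases to $m_\zeta(F)$ as $\varepsilon\to0$, which gives semicontinuity. If $F$ depends holomorphically on a parameter, then
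\[
\partial\bar\partial\,\tau\log(F^*F+\varepsilon)=\varepsilon\,\tau\big((F^*F+\varepsilon)^{-1}F'^*(FF^*+\varepsilon)^{-1}F'\big)\ge0 .
\]
So $\tau\log((F^s)^*F^s+\varepsilon)$ is plurisubharmonic in $s$. It does not depend on the imaginary part of $s$, since multiplying $x$ and $y$ by numbers in $S^1$ preserves $\tau$. Hence it is convex on $\R^2$, and so is its limit. The upper bound in \eqref{two} is the norm estimate.

For the lower bound choose $w$ maximizing $\log|F_w|+2|w|^2$. Then $\log|F_w|\ge\log\|F\|-(C-1)$, and at $s=4w$ we have
\[
|F^s_{w'}|\le e^{-2|w'-w|^2}|F^s_w|\qquad\text{for all }w' .
\]
Now $\sum_{w'\neq w}e^{-2|w'-w|^2}<0.62<1-e^{-1}$. Thus for $s$ near $4w$ we can write
\begin{equation}\label{dom}
F^s=F_we^{\langle w,s\rangle}x^{w_1}y^{w_2}(1+u_s),
\end{equation}
where the absolute values of the coefficients of $u_s$ sum to less than $1-e^{-1}$. The number $\log\det(1+u_s)=\mathrm{Re}\,\tau\log(1+u_s)$ is at least $-1$. It is independent of $s$, because each $\tau(u_s^k)$ is. Therefore
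\begin{equation}\label{aff}
m_\zeta(F^s)=\kappa+\langle w,s\rangle\quad\text{near }s=4w,\qquad\text{with }\kappa\ge\log\|F\|-C .
\end{equation}
A convex function lies above any affine function with which it agrees on an open set. So $m_\zeta(F)\ge\kappa$.
\end{proof}

The next estimate is the main analytic step. Its constant does not depend on $n$.

\begin{prop}\label{lsc}
Let $\zeta_0$ have order $n$ and let $0\neq F_0\in\C^\Delta$. Then
\[
\liminf_{(\zeta,F)\to(\zeta_0,F_0)}m_\zeta(F)\ge\tfrac1n\big(\log\|N_{\zeta_0}F_0\|-C\big).
\]
\end{prop}

\begin{proof}
Apply \eqref{dom} and \eqref{aff} with $\zeta=1$ to the commutative polynomial $N=N_{\zeta_0}F_0$, which is nonzero and supported in $\Delta$. Let $w$ and $\kappa\ge\log\|N\|-C$ be the resulting data and put $s_0=4w/n$. By \eqref{rat},
\[
m_{\zeta_0}(F_0^s)=\kappa/n+\langle w,s\rangle\qquad\text{for $s$ near }s_0 .
\]
Fix such an $s$. By the Cayley--Hamilton theorem there is a Laurent polynomial $G$ in $x,y$ with $GF_0=N(x^n,y^n)$ in $\Rh_{\zeta_0}$. In $G^sF_0^s$ one coefficient exceeds the sum of all the others in absolute value, by \eqref{dom}. The coefficients of the product $G^sF^s$, formed in $\Rh_\zeta$, depend continuously on $(\zeta,F)$. So near $(\zeta_0,F_0)$ the operators $G^sF^s$, and hence the $F^s$, are uniformly bounded below. By polynomial approximation of the logarithm on a compact interval in $(0,\infty)$, the function $m_\zeta(F^s)$ is continuous at $(\zeta_0,F_0)$.

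Now fix a small $\delta>0$. Convexity gives
\[
m_\zeta(F)\ge\delta^{-1}\big((1+\delta)\,m_\zeta(F^{s_0})-m_\zeta(F^{(1+\delta)s_0})\big),
\]
and the right hand side tends to $\kappa/n$.
\end{proof}

We now recall the relation with Ljapunov exponents. Let $\Phi=x^r+a_{r-1}(y)x^{r-1}+\dots+a_0(y)$ have rational coefficients, with $a_0\neq0$. Let $A$ be its companion matrix, with ones above the diagonal and last row $(-a_0,\dots,-a_{r-1})$. Put $A_k(y)=A(\zeta^{k-1}y)\cdots A(\zeta y)A(y)$. The matrix $x-A$ sends the column $(1,x,\dots,x^{r-1})^t$ to $(0,\dots,0,\Phi)^t$. After column operations it is triangular, so it has the same determinant as $\Phi$, up to sign in the finite dimensional case. For $\zeta$ of order $n$ this gives
\begin{equation}\label{curv}
N_\zeta\Phi=\pm\det(X-A_n(y)).
\end{equation}
The matrix $A_n$ is called the curvature at $\zeta$. Suppose instead that $\zeta$ is not a root of unity and that $A$ has no pole on $S^1$. Then \cite{D2}, Theorem 9, applied to $1-Ax^{-1}$, gives
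\begin{equation}\label{ljap}
m_\zeta(\Phi)=\sum_j\chi_j^+ ,
\end{equation}
where $\chi_1\ge\dots\ge\chi_r$ are the Ljapunov exponents of the cocycle $(A_k)$.

\begin{prop}\label{cont}
Let $0\neq f\in R$ and let $\zeta\in S^1$ be transcendental. Then $m_{\zeta'}(f)\to m_\zeta(f)$ as $\zeta'\to\zeta$ through roots of unity.
\end{prop}

\begin{proof}
After multiplying by a power of $x$ we have $f=b\Phi$ with $b\in S$ and $\Phi$ as above, its coefficients now depending on $q$. By proposition \ref{conv} the convex functions $s\mapsto m_{\zeta'}(f(\zeta')^s)$ are locally bounded, uniformly for $\zeta'$ near $\zeta$. So they are equicontinuous. It therefore suffices to prove the assertion with $y$ replaced by $e^ty$, for all small $t\neq0$. Thus we may assume that $b(\zeta,y)$ has no zero on $S^1$. Then $m_{\zeta'}(b)\to m_\zeta(b)$, and the companion matrices converge uniformly on an annulus.

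Let $L^i(\zeta')=\lim_k\frac1k\int\log\|\bigwedge^iA_k\|\,d\mu$, and $L^0=0$. By \cite{AJS}, Theorem 1.5, these numbers are jointly continuous in the frequency and the analytic cocycle at every irrational frequency. If $\zeta'$ has order $n$, then $nL^i(\zeta')$ is the integral of the logarithm of the spectral radius of $\bigwedge^iA_n$. By \eqref{rat}, \eqref{curv} and Jensen's formula we get $m_{\zeta'}(\Phi)\ge L^i(\zeta')$ for all $i$. Using \eqref{ljap},
\[
\liminf m_{\zeta'}(\Phi)\ge\max_iL^i(\zeta)=m_\zeta(\Phi).
\]
Upper semicontinuity gives the opposite inequality.
\end{proof}

The primitive $n$-th roots of unity become dense in $S^1$ as $n\to\infty$. So proposition \ref{cont} applies along any infinite set of orders.

\section{Elements of determinant one}

For the applications we allow denominators. Let $\sigma$ be the substitution $y\mapsto qy$, and let $\Dh=\Q(q,y)[x^{\pm1}]$ with $xa=\sigma(a)x$. This is the localization of $R$ at $S\setminus\{0\}$. Every nonzero $\Phi\in\Dh$ has the form
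\[
\Phi=c\,\Phi_0,\qquad\Phi_0=g^{-1}f,
\]
with $c\in\Q(q)^\times$ and with $f\in R$, $g\in S$ primitive. We extend $N_\zeta$, $m_\zeta$, $m$ and leading coefficients to such fractions by multiplicativity. Then $N_\zeta\Phi_0$ is defined for every root of unity, and we write $\bar\Phi_0=N_1\Phi_0$. We call $\Phi$ {\it integral} if $N_\zeta\Phi\in Z_\zeta$ for almost all roots of unity $\zeta$. Elements of $R$ are integral.

\begin{theorem}\label{core}
Let $\Phi=c\,\Phi_0$ be integral and let $v$ be the leading coefficient of $\Phi_0$.\\
{\bf a} We have $c,v\in\Lambda$ and $m_\zeta(\Phi_0)\ge\log|v(\zeta)|$ for all $\zeta\in S^1$. Hence $m(\Phi)\ge m(c)+m(v)\ge0$.\\
{\bf b} If $m(\Phi)=0$, then $c$ is cyclotomic, $v=\pm q^k$, and $m_\zeta(\Phi_0)=0$ for almost every $\zeta$. Moreover $\bar\Phi_0\in\Z[X^{\pm1},Y^{\pm1}]$, and $N_\zeta\Phi_0=\bar\Phi_0$ for all $\zeta$ of sufficiently large prime order.
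\end{theorem}

\begin{proof}
{\bf a} Call a maximal ideal of $\Lambda$ bad if it contains all coefficients of $f$ or all coefficients of $g$. By primitivity there are only finitely many bad ideals.

Let $\mathfrak m$ be any other maximal ideal. It contains $\varphi_n$ for infinitely many $n$, namely for $n=e\ell^j$, where $\ell$ is the characteristic of $\Lambda/\mathfrak m$ and $e$ is the order of $q$ in this field. Take such an $n$ large, and let $\ep$ be the corresponding prime of $\Z[\zeta]=\Lambda/\varphi_n$. Both $N_\zeta f$ and $N_\zeta g$ are nonzero modulo $\ep$. By Gauss's lemma the coefficients of the Laurent polynomial $N_\zeta\Phi_0$ are $\ep$-integral, and one of them is a $\ep$-unit. It follows that $v(\zeta)$ and $c(\zeta)$ are $\ep$-integral.

An irreducible factor of the denominator of $c$ or $v$ would lie in infinitely many maximal ideals. Only finitely many of these are bad or contain the numerator, and any other one gives a contradiction. So $c,v\in\Lambda$.

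The Mahler measure of a Laurent polynomial is at least the absolute value of its leading coefficient. By \eqref{rat} this gives $m_\zeta(\Phi_0)\ge\log|v(\zeta)|$ at almost all roots of unity. Now $m_\zeta(f)$ is upper semicontinuous. The function $m_\zeta(g)$ is continuous, being the logarithmic Mahler measure of a nonzero polynomial in $y$ of bounded degree. So the inequality holds for all $\zeta$.

{\bf b} If $m(\Phi)=0$, then $c$ and $v$ are cyclotomic and $m_\zeta(\Phi_0)=\log|v(\zeta)|$ almost everywhere. By \eqref{two} the function $m_\zeta(\Phi_0)$ is bounded. Hence $v$ has no zero on $S^1$, and so $v=\pm q^k$. Thus $m_\zeta(f)=m_\zeta(g)$ almost everywhere.

Let $f$ be supported in $\Delta$. Proposition \ref{lsc} and the continuity of $m_\zeta(g)$ give, at every root of unity,
\begin{equation}\label{bound}
\log\|N_\zeta f\|\le C+m(N_\zeta g).
\end{equation}
Therefore $m(N_\zeta\Phi_0)\le C+\log|\Delta|$. For almost all $\zeta$, the $N_\zeta\Phi_0$ are Laurent polynomials supported in a fixed finite set. By Mahler's inequality their coefficients are bounded independently of $\zeta$. This includes all Galois conjugates.

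For distinct primes $p$ the $\varphi_p$ are comaximal. So for large $p$ no bad ideal contains $\varphi_p$, and $N_\zeta\Phi_0\in Z_\zeta$ for $\zeta$ of order $p$, by the argument in {\bf a}. Proposition \ref{cong}, applied to $f$ and $g$, shows that
\[
\bar g\,N_\zeta\Phi_0-\bar f\in pZ_\zeta .
\]
All conjugates of the coefficients of the left hand side are bounded, while a nonzero element of $p\Z[\zeta]$ has a conjugate of absolute value at least $p$. Hence the left hand side vanishes for large $p$.
\end{proof}

Write a nonzero element of $R$ as $cf$ with $c\in\Lambda$ and $f$ primitive. Its determinant is one if and only if $c$ is cyclotomic and $f$ has determinant one. So the following theorem covers all of $R$.

\begin{theorem}\label{kron}
For a primitive $f\in\Z\Gamma$ supported in $\Delta$ the following are equivalent.\\
{\bf i} $\ddet_{\Nh\Gamma}f=1$.\\
{\bf ii} $\ddet_{\Rh_\zeta}f(\zeta)=1$ for almost every $\zeta\in S^1$.\\
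{\bf iii} $\|N_\zeta f\|\le B$ for all roots of unity $\zeta$.\\
{\bf iv} The set of all $N_\zeta f$ is finite.\\
{\bf v} $N_\zeta f=\bar f$ for all $\zeta$ whose order has no prime factor $\le2B$.\\
{\bf vi} $N_\zeta f=\bar f$ for infinitely many roots of unity $\zeta$.
\end{theorem}

\begin{proof}
Theorem \ref{core} shows that {\bf i} implies {\bf ii}, and the converse is clear. Proposition \ref{lsc} shows that {\bf ii} implies {\bf iii}.

Assume {\bf iii}. If $p^j>2B$ exactly divides the order of $\zeta$, then the coefficients of $N_\zeta f-N_{\zeta^p}f$ are divisible by $p^j$ and have all conjugates bounded by $2B$. So they vanish. Repeating this step, we replace $\zeta$ by a root of unity whose order has no prime power divisor greater than $2B$. This proves {\bf iv} and {\bf v}. Clearly {\bf v} implies {\bf vi}.

Under {\bf iv} or {\bf vi} there are infinitely many $n$ such that $m_\zeta(f)=O(1/n)$ at all primitive $n$-th roots of unity, by \eqref{rat} and Galois conjugation. Proposition \ref{cont} then gives {\bf ii}.
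\end{proof}

\begin{rem}
Let $f_e$ be the part of $f$ on an edge $e$ of its Newton polygon. Up to a monomial it lies in a commutative subring of $R$, and $N_\zeta f_e$ is the corresponding part of $N_\zeta f$. So {\bf iv} and proposition \ref{cont} force $m(f_e)=0$. Conversely, suppose that the polygon has no interior lattice point and that every $f_e$ is primitive with $m(f_e)=0$. Then {\bf iv} holds for the $f_e$, and hence for $f$. This accounts for the two examples in the introduction.
\end{rem}

There is also a test for positive entropy which depends only on the abelianization. Put $U_p(\sum c_{ab}x^ay^b)=\sum c_{pa,pb}\,x^ay^b$.

\begin{cor}
If $f$ satisfies the conditions of theorem \ref{kron}, then $U_p(\bar f^{\,p})\equiv\bar f\pmod{p^2}$ for all primes $p>2B$.
\end{cor}

\begin{proof}
Let $\zeta$ have order $p$, and let $\theta:R/\varphi_pR\to Z_\zeta$ retain the central monomials. The matrix trace is $p\theta$, so
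\[
N_\zeta(1-Tf)=\exp\Big(-p\sum_k\theta(f^k)T^k/k\Big).
\]
Comparing coefficients of $T^p$ gives $N_\zeta f\equiv\theta(f^p)$ modulo $p^2$.

Write $f=\sum\gamma_i$ with $\gamma_i\in\pm\Gamma$ and expand $f^p$. The terms $\gamma_i^p$ sum to $\bar f(X,Y)$. The other words come in cyclic orbits of size $p$, on which $\theta$ is constant. Hence $\theta(f^p)\equiv U_p(\bar f^{\,p})$ modulo $p(1-\zeta)$. Now use {\bf v} and the equality $\Z\cap p(1-\zeta)\Z[\zeta]=p^2\Z$.
\end{proof}

\section{Finiteness and a gap}

The following proposition is related to Loxton's theorem on cyclotomic integers with bounded conjugates \cite{Lo}. The point here is that the bound may fail on a set of small measure.

\begin{prop}\label{sparse}
Let $B\ge1$. Let $E_i\in\Q(q)$ have denominators $b_i\in\Lambda$, and assume that
\begin{equation}\label{adm}
m(b_i)\to0\qquad\text{and}\qquad\int_{S^1}\log^+(|E_i|/B)\,d\mu\to0 .
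\end{equation}
Then for large $i$ the function $E_i$ lies in $\Lambda$. It has at most $B^2$ terms, with coefficients at most $B+1$ in absolute value.
\end{prop}

\begin{proof}
Call a sequence with property \eqref{adm} admissible. Let $\tilde E_i$ be the function on $S^1$ obtained from $E_i$ by radial projection onto the disc of radius $B$. Then $E_i-\tilde E_i\to0$ in measure. If $E_i\neq0$, Jensen's inequality gives
\begin{equation}\label{one}
\log\|\tilde E_i\|_2\ge\int\log|\tilde E_i|\,d\mu\ge-m(b_i)-\int\log^+(|E_i|/B)\,d\mu=-o(1).
\end{equation}

Suppose that $E\neq0$ is not a monomial. It has a zero or a pole in $\C^\times$, so there is a largest $j$ such that $E=q^aG(q^{2^j})$ with $a\in\Z$ and $G\in\Q(q)$. Put
\[
E'=q^aG(-q^{2^j}),\qquad E^\pm=\tfrac12(E\pm E').
\]
By maximality of $j$, both $E^+$ and $E^-$ are nonzero. The function $|E'|$ is a rotation of $|E|$. If $G=u/b$ in lowest terms, then the even and odd parts of $G$ have denominators dividing $b(q)b(-q)$, because $u(q)b(-q)\equiv u(-q)b(q)$ modulo $2$.

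Hence this splitting turns an admissible sequence $E_i$ into two admissible sequences $E_i^\pm$. The uniformly bounded functions $\widetilde{E_i^\pm}-\frac12(\tilde E_i\pm\widetilde{E_i'})$ tend to zero in measure, and therefore in $L^2$. The parallelogram law gives
\begin{equation}\label{par}
\|\widetilde{E_i^+}\|_2^2+\|\widetilde{E_i^-}\|_2^2=\|\tilde E_i\|_2^2+o(1).
\end{equation}

Let $k=\lfloor B^2\rfloor$. Suppose that along a subsequence $E_i$ is not a sum of at most $k$ monomials. We can then split $k$ times in succession, each time choosing a piece which is not a monomial. This yields $k+1$ admissible sequences of nonzero functions. By \eqref{one} and \eqref{par} we get $k+1\le B^2$, a contradiction.

So for large $i$ the function $E_i$ is a Laurent polynomial over $\Q$ with at most $k$ terms. Its denominator is a positive integer whose logarithm tends to zero, and thus equals $1$. Finally, at most $k-1$ splittings separate the terms of $E_i$. An admissible sequence of monomials has coefficients at most $B+o(1)$.
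\end{proof}

By a {\it family} we mean a set of elements
\[
f_a=\sum_{l=1}^k\epsilon_l\,q^{a_l}x^{u_l}y^{v_l},
\]
where the signs $\epsilon_l$ and the exponents $u_l,v_l$ are fixed, and $a$ runs through the integer points of an affine subspace of $\Q^k$.

\begin{theorem}\label{gap}
Fix $\Delta$.\\
{\bf a} The primitive elements of $\Z\Gamma$ which are supported in $\Delta$ and have determinant one form a finite union of families.\\
{\bf b} There is an $\varepsilon(\Delta)>0$ such that every other primitive $f$ supported in $\Delta$ satisfies $\log\ddet_{\Nh\Gamma}f\ge\varepsilon(\Delta)$.
\end{theorem}

\begin{proof}
Call a family good if its members are primitive, are supported in $\Delta$ and have determinant one.

\begin{claim}
Every sequence of primitive $f_i$ supported in $\Delta$ with $m(f_i)\to0$ has a subsequence contained in one good family.
\end{claim}

The claim implies {\bf b} at once. For {\bf a}, enumerate the countably many good families. If no finite number of them sufficed, we could choose $f_i$ of determinant one outside the first $i$ families, contrary to the claim.

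\medskip\noindent{\bf Proof of the claim}
Let $v_i$ be the leading coefficient of $f_i$. By theorem \ref{core}\,{\bf a} we have $m(v_i)\to0$. The function $m_\zeta(f_i)-\log|v_i(\zeta)|$ is non-negative and has integral at most $m(f_i)$. By \eqref{two} it dominates $\log^+(|f_{i,w}/v_i|/B)$ for each $w\in\Delta$. So proposition \ref{sparse} applies to $f_{i,w}/v_i$.

For large $i$ it follows that $v_i$ divides all coefficients of $f_i$. By primitivity $v_i$ is a unit, and hence $m_\zeta(f_i)\ge0$ for all $\zeta$. It also follows that $f_i$ is a sum of a bounded number of elements of $\pm\Gamma$. After passing to a subsequence we may therefore write $f_i=f_{a(i)}$, with fixed $k,\epsilon_l,u_l,v_l$, where the largest of the exponents $(u_l,v_l)$ occurs only once. In particular every $f_a$ is primitive.

For $a\in\Z^k$ let $T_a=\{(\zeta,\zeta^{a_1},\dots,\zeta^{a_k}):\zeta\in S^1\}$. Among the closed subgroups of $(S^1)^{k+1}$ which contain $T_{a(i)}$ for infinitely many $i$, choose a minimal one $T$, and keep only these $i$. A nontrivial character of $T$ is trivial on only finitely many $T_{a(i)}$. By Weyl's criterion the Haar measures of the $T_{a(i)}$ converge to that of $T$.

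For $t=(t_0,\dots,t_k)\in T$ put $F_t=\sum_l\epsilon_lt_lx^{u_l}y^{v_l}$, a nonzero element of $\C^\Delta$. Suppose that $\|N_{t_0}F_t\|>B$ for some $t\in T$ such that $t_0$ is a root of unity. By proposition \ref{lsc} there are $\delta>0$ and a non-empty open set $O\subset T$ with $m_{t_0'}(F_{t'})\ge\delta$ for all $t'\in O$. Since $m_\zeta(f_i)\ge0$ everywhere, $\liminf m(f_i)$ is then at least $\delta$ times the Haar measure of $O$. This contradicts $m(f_i)\to0$.

Hence every $f_a$ with $T_a\subset T$ satisfies condition {\bf iii} of theorem \ref{kron}. The inclusion $T_a\subset T$ is a system of affine equations for $a$ with integer coefficients. So these $f_a$ form a good family.
\end{proof}

\section{Algebraic actions of entropy zero}

For a countable left $R$-module $M$ let $h(M)$ be the entropy of the action of $\Gamma$ on the Pontrjagin dual of $M$. It is additive in exact sequences \cite{Li}, and $h(R/Rf)=m(f)$ for $f\neq0$ \cite{LT}.

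Let $M$ be finitely generated and let $\zeta$ have prime order $p$. Then $(M/\varphi_pM)[1/p]$ is a finitely generated module over the normal domain $Z_\zeta[1/p]$. If it is a torsion module, let $\ddiv_p(M)$ be its divisor. This is the sum of the primes of height one, weighted by the lengths of the localizations.

\begin{theorem}\label{mod}
For a finitely generated $\Z\Gamma$-module $M$ the following are equivalent.\\
{\bf i} $h(M)=0$.\\
{\bf ii} There is a nonzero $P\in\Z[X^{\pm1},Y^{\pm1}]$ such that $\ddiv_p(M)$ is defined and equals $p\,\ddiv(P)$ for all large primes $p$.\\
{\bf iii} There is such a $P$ for which this holds for infinitely many primes $p$.
\end{theorem}

\begin{proof}
The ring $R$ is a Noetherian domain. If $M$ is not a torsion module, it contains a copy of $R$, so $h(M)=\infty$. It also has a nonzero homomorphism to $R$, so $\ddiv_p(M)$ is undefined for large $p$. Hence we may assume that $M$ is torsion.

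\begin{claim}
In the Grothendieck group of finitely generated torsion modules we have $[M]=[R/Rf]-[R/Rg]$ with nonzero $f\in R$ and $g\in S$.
\end{claim}

\noindent{\bf Proof of the claim}
Classes of this form constitute a subgroup together with their sums, in the following sense: since $[R/Rff']=[R/Rf]+[R/Rf']$, the set of such classes is closed under addition. So we may assume that $M=R/I$ is cyclic. The ring $\Dh$ is Euclidean, so $\Dh I=\Dh f_1$ with $f_1\in I$. The kernel of $R/Rf_1\to M$ belongs to the category $\mathcal T$ of finitely generated modules which vanish after localization to $\Dh$. Consider the localization sequence \cite{Q}
\[
K_1(\Dh)\to K_0(\mathcal T)\to K_0(R)\to K_0(\Dh).
\]
As an iterated skew Laurent extension of $\Z$, the ring $R$ is regular with $K_0(R)=\Z$, c.f. \cite{MR}, Ch.~12. So the last map is injective and the first is surjective. Since $\Dh$ is Euclidean, $K_1(\Dh)$ is generated by the units $a(q,y)x^i$. Hence every class in $K_0(\mathcal T)$ has the form $[R/Rg_1]-[R/Rg_2]$ with $g_1,g_2\in S$. The claim follows with $f=g_2f_1$ and $g=g_1$.

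\medskip
Put $\Phi=g^{-1}f$. By additivity, $h(M)=m(\Phi)$. We show next that $\Phi$ is integral.

Let $\zeta$ have order $n$, write $\varphi=\varphi_n$, and let $M[\varphi]$ be the kernel of $\varphi$ on $M$. Each generator of $M$ is killed by a nonzero element of $R$, and the $\Lambda$-torsion of $M$ is killed by one nonzero $a\in\Lambda$. So for almost all $\zeta$ both $M/\varphi M$ and $M[\varphi]$ are torsion modules over $Z_\zeta$. We can then define
\[
\delta_\zeta(M)=\ddiv(M/\varphi M)-\ddiv(M[\varphi]).
\]
By the snake lemma this is additive in exact sequences. Right multiplication by $f$ on $R/\varphi R$ has determinant $(N_\zeta f)^n$ over $Z_\zeta$. The relation in the claim involves only finitely many modules. Therefore
\begin{equation}\label{div}
\delta_\zeta(M)=n\,\ddiv(N_\zeta\Phi)\qquad\text{for almost all }\zeta .
\end{equation}
The $\varphi$-power torsion $M'$ of $M$ has a finite filtration whose quotients are killed by $\varphi$ and by $a$. On each of these quotients $\delta_\zeta$ vanishes. So $\delta_\zeta(M)=\delta_\zeta(M/M')$, and this divisor is effective because $\varphi$ is injective on $M/M'$. Since $Z_\zeta$ is normal, $\Phi$ is integral.

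The sum of the submodules $M[\varphi_p]$ over the primes $p$ is direct. As $M$ is Noetherian, they vanish for large $p$. Then \eqref{div} says that $\ddiv_p(M)=p\,\ddiv(N_\zeta\Phi)$ over $Z_\zeta[1/p]$.

Assume {\bf i}. By theorem \ref{core} we have $N_\zeta\Phi=c(\zeta)^p\bar\Phi_0$ for large $p$, with $c$ cyclotomic. For large $p$ the number $c(\zeta)$ is a unit in $\Z[\zeta,1/p]$. This gives {\bf ii} with $P=\bar\Phi_0$, and {\bf ii} implies {\bf iii}.

Assume {\bf iii}. For infinitely many $p$, the polynomial $N_\zeta\Phi$ is the product of $P$, a monomial and a unit of $\Z[\zeta,1/p]$. Let $v\in\Lambda$ be the leading coefficient of $\Phi$, and let $v_P$ be that of $P$. Comparing leading coefficients and using \eqref{rat} gives $m_\zeta(\Phi)=\log|v(\zeta)|+O(1/p)$ at all primitive $p$-th roots of unity. By proposition \ref{cont} we get $m(\Phi)=m(v)$.

Moreover $v(\zeta)^p$ and $v_P$ have the same valuation at each prime not above $p$. These primes are unramified, so for large $p$ this valuation is less than $p$, and hence zero. The norm of $v(\zeta)$ is thus $\pm p^e$, where $e$ is the order of $v$ at $q=1$. By Gelfond's theorem, c.f. \cite{EW}, Ch.~1, the logarithm of the absolute value of this norm, divided by $p$, tends to $m(v)$. Hence $m(v)=0$, and {\bf i} follows.
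\end{proof}

\begin{rem}
An algebraic action of an amenable group has completely positive entropy if and only if all its nontrivial algebraic factors have positive entropy \cite{CL}. So the action dual to any countable $\Z\Gamma$-module has completely positive entropy if and only if no nonzero cyclic submodule satisfies {\bf ii}.
\end{rem}

\section{Holonomic sequences and the colored Jones polynomial}

Put $K=\Q(q)$. The germs at infinity of sequences $J=(J_n)$ in $K$ form a $\Dh$-module, with $(xJ)_n=J_{n+1}$ and $(yJ)_n=q^nJ_n$. A nonzero germ is $q$-holonomic if it is killed by a nonzero element of $\Dh$. It then has a unique monic annihilator $\Phi=x^r+\dots+a_0$ of minimal order, and $a_0\neq0$.

The next theorem is modelled on the Chudnovsky theorem for $G$-functions \cite{CC}. A different $q$-analogue, based on the cyclotomic places of $K$, is due to Di Vizio \cite{DV}.

\begin{theorem}\label{seq}
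Let $J$ be a $q$-holonomic sequence in $\Z[q^{\pm1}]$ such that
\begin{equation}\label{small}
\int_{S^1}\log^+\max_{l\le n}|J_l(\zeta)|\,d\mu(\zeta)=o(n).
\end{equation}
Then its minimal operator $\Phi$ has no pole along $q=1$, and $N_\zeta\Phi=\bar\Phi$ for all $\zeta$ of sufficiently large prime order $p$. Equivalently, the curvature $A_p(\zeta,y)$ has the same characteristic polynomial as $A(1,y^p)$.
\end{theorem}

\begin{proof}
Let $A$ be the companion matrix of $\Phi$, and put $A_k=\sigma^{k-1}(A)\cdots\sigma(A)A$ and $v_n=(J_n,\dots,J_{n+r-1})^t$. Choose $n_0$ such that for $n\ge n_0$ the matrix $A(q^n)$ is defined and $v_{n+1}=A(q^n)v_n$. By minimality, no nonzero row $P\in K(y)^r$ satisfies $P(q^n)v_n=0$ for all large $n$. We first make this quantitative.

\begin{claim}
There is a constant $C_1$ such that no nonzero $P\in K[y]^r$ of degree at most $d$ satisfies $P(q^n)v_n=0$ for all $n_0\le n\le rd+C_1$.
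\end{claim}

\noindent{\bf Proof of the claim}
Put $P_i=\sigma^i(P)A_i$, so that $P_i(q^n)v_n=P(q^{n+i})v_{n+i}$. Let $\rho\le r$ be maximal such that $P_0,\dots,P_{\rho-1}$ are independent over $K(y)$. Their span $U$ is stable under $Q\mapsto\sigma(Q)A$. Let $U(n)$ be the space of values at $y=q^n$ of those elements of $U$ which are regular there. Then $U(n+1)A(q^n)\subset U(n)$ for $n\ge n_0$. So $U(n)v_n=0$ for one such $n$ would imply the same for all larger $n$, which is impossible.

Suppose that $P(q^l)v_l=0$ for $n\le l<n+r$, where $n\ge n_0$. Then the rows $P_0(q^n),\dots,P_{\rho-1}(q^n)$ annihilate $v_n$, so they do not span $U(n)$. Hence they are dependent. A fixed nonzero $\rho\times\rho$ minor of $(P_i)$ thus vanishes at $q^n$. Its numerator has degree at most $rd+O(1)$, and the claim follows.

\medskip
Write the first row of $A_k$ as $b_k^{-1}\mathbf a_k$, where $\mathbf p_k=(b_k,\mathbf a_k)\in\Lambda[y]^{r+1}$ has coprime entries. The degree $D$ of $\mathbf p_k$ in $y$ is $O(k)$. Let $\|\cdot\|_2$ denote the Euclidean norm.

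\begin{claim}
We have $H_k:=\iint\log\|\mathbf p_k(\zeta,\eta)\|_2\,d\mu(\zeta)\,d\mu(\eta)=o(k)$.
\end{claim}

\noindent{\bf Proof of the claim}
Consider the following linear system for the coefficients of a vector $(b,\mathbf a)\in K[y]^{r+1}$ of degree at most $D+k$:
\[
b(q^n)J_{n+k}=\mathbf a(q^n)v_n\qquad\text{for }n_0\le n\le r(2D+k)+C_1 .
\]
The vector $\mathbf p_k$ is a solution. For any solution, the first claim applied to $b\,\mathbf a_k-b_k\mathbf a$ shows that this row is zero. Hence the vectors $y^j\mathbf p_k$ with $0\le j\le k$ form a basis of the solutions. They remain independent modulo every irreducible element of $\Lambda$. So their exterior product $\omega$ has coprime coordinates in $\Lambda$.

Let $\omega'$ be the exterior product of a maximal independent set of equations. Up to order and signs, its coordinates are those of $e\omega$ for some $e\in K^\times$. They lie in $\Lambda$, so $e\in\Lambda$ and $m(e)\ge0$. The system has $O(k)$ equations and unknowns, and its entries have the form $\pm q^iJ_l$ with $l=O(k)$. Hadamard's inequality and \eqref{small} give
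\[
\int\log\|\omega(\zeta)\|_2\,d\mu\le\int\log\|\omega'(\zeta)\|_2\,d\mu=o(k^2).
\]
On the other hand, by Gram--Schmidt and Parseval, $\|\omega(\zeta)\|_2$ is a product of $k+1$ norms in $L^2(S^1)^{r+1}$ of vectors $h(y)\mathbf p_k(\zeta,y)$ with $h$ monic. Since $m(h)\ge0$, Jensen's inequality bounds each of these norms below by $\exp\int\log\|\mathbf p_k(\zeta,\eta)\|_2\,d\mu(\eta)$. Therefore $(k+1)H_k=o(k^2)$, as claimed.

\medskip
The rows of $A_k$ are the first rows of $A_k,\dots,A_{k+r-1}$. Let $d_k\in S$ be the least common denominator of the entries of $A_k$. Since $0\le m(b_k)\le H_k$, we obtain
\begin{equation}\label{size}
m(d_k)=o(k)\qquad\text{and}\qquad\iint\log^+\|A_k\|\,d\mu\,d\mu=o(k).
\end{equation}
Let $\zeta$ be transcendental. Formula \eqref{ljap} applies on the circles $|y|=e^t$ for small $t\neq0$, and it bounds the logarithmic determinant by $\frac rk\int\log^+\|A_k(\zeta,e^t\eta)\|\,d\mu(\eta)$. Both quantities are differences of convex functions of $t$, so we may let $t\to0$. Integrating over $\zeta$ and using \eqref{size} gives $m(\Phi)\le0$.

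Next we remove the poles. Factor $d_1=g_0g_1$, where $g_0$ collects the irreducible factors with $m=0$. The element $d_k$ divides $\prod_{j<k}\sigma^j(d_1)$, and $\sigma$ preserves Mahler measures. By \eqref{size}, $d_k$ therefore divides the product of $\prod_{j<k}\sigma^j(g_0)$ and of $o(k)$ shifts of $g_1$.

Let $\zeta$ have order $n$ with $d_1(\zeta,y)\neq0$, and let $\nu$ be the valuation at a height one prime of $\Z[\zeta][y^{\pm1}]$. Only finitely many shifts of $g_1$ are distinct at $q=\zeta$. Since $A_{nk}(\zeta,y)=A_n(\zeta,y)^k$, the entries of this power have valuation at least $-k\,\nu(N_\zeta g_0)-o(k)$. So the eigenvalues of the curvature have valuation at least $-\nu(N_\zeta g_0)$. By \eqref{curv} the operator $\Psi=g_0^r\Phi$ is integral.

We have $m(\Psi)=m(\Phi)\le0$, so theorem \ref{core}\,{\bf b} applies to $\Psi=c\,\Psi_0$. It also applies to $g_0=c_0g$, with $g$ primitive. The leading coefficients of $\Psi_0$, $g$ and $\Phi$ are all units of $\Lambda$. Hence $c/c_0^r$ is a unit, and $\Phi=\pm q^kg^{-r}\Psi_0$. This is regular along $q=1$, and the identity $N_\zeta\Phi=\bar\Phi$ follows from the same identity for $g$ and $\Psi_0$. The last assertion is \eqref{curv}.
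\end{proof}

\begin{cor}\label{knot}
The conclusion of theorem \ref{seq} holds for the normalized colored Jones polynomials $J_n\in\Z[q^{\pm1}]$ of every knot.
\end{cor}

\begin{proof}
By \cite{GL} the sequence is $q$-holonomic. The state sum in \cite{GL}, \S\,3, writes $J_n$ as a sum of $n^{O(1)}$ terms. Each term is a signed power of $q^{1/4}$ times a bounded number of factors $(q;q)_j^{\pm1}$ with $j=O(n)$, where $(q;q)_j=\prod_{i=1}^j(1-q^i)$. So it suffices to show that
\[
\int_{S^1}\max_{j\le n}\Big|\sum_{i=1}^j\log|1-\zeta^i|\Big|\,d\mu(\zeta)=o(n).
\]
Write $\log|1-\zeta|$ as a trigonometric polynomial of mean zero plus a function of $L^1$-norm less than $\varepsilon$. The second part contributes at most $\varepsilon n$. The sums of the first part are uniformly $O(n)$, and they are bounded in $j$ whenever $\zeta$ is not a root of unity. They contribute $o(n)$ by dominated convergence.
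\end{proof}

\begin{rem}
For the figure eight knot put $u_n=(1-q^{-n})J_n$ and
\[
f=(y-qy^{-1})x-(y-y^{-1})(y^2+y^{-2}-y-y^{-1}-q-q^{-1})+(y-q^{-1}y^{-1})x^{-1}.
\]
Then $fu$ is a Laurent polynomial in $q$ and $y=q^n$, c.f. \cite{T}, \S\,3.2, and the minimal order of a homogeneous recursion is three \cite{G}. So the minimal operator of $u$ is
\[
x\,\big(x-\sigma(h)/h\big)\,(y-qy^{-1})^{-1}f
\]
for some nonzero $h\in\Q(q,y)$. At roots of unity of large prime order, the first three factors have norms $X$, $X-1$ and $(Y-Y^{-1})^{-1}$. Theorems \ref{seq} and \ref{kron} therefore give $\ddet_{\Nh\Gamma}f=1$. The abelianization is
\[
\bar f=(y-y^{-1})(x+x^{-1}-y^2-y^{-2}+y+y^{-1}+2).
\]
Its second factor is the $A$-polynomial of the knot, which defines a curve of genus one and has Mahler measure greater than one.
\end{rem}

\begin{thebibliography}{LSW}
\bibitem[Av]{Av} A.~Avila, Global theory of one-frequency Schr\"odinger operators. Acta Math. 215 (2015).
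\bibitem[AJS]{AJS} A.~Avila, S.~Jitomirskaya, C.~Sadel, Complex one-frequency cocycles. J. Eur. Math. Soc. 16 (2014).
\bibitem[Bo]{Bo} D.~Boyd, Kronecker's theorem and Lehmer's problem for polynomials in several variables. J. Number Theory 13 (1981).
\bibitem[CC]{CC} D.~V.~Chudnovsky, G.~V.~Chudnovsky, Applications of Pad\'e approximations to Diophantine inequalities in values of $G$-functions. Lecture Notes in Math. 1135 (1985).
\bibitem[CL]{CL} N.-P.~Chung, H.~Li, Homoclinic groups, IE groups, and expansive algebraic actions. Invent. Math. 199 (2015).
\bibitem[D1]{D1} C.~Deninger, Fuglede--Kadison determinants and entropy for actions of discrete amenable groups. J. Amer. Math. Soc. 19 (2006).
\bibitem[D2]{D2} C.~Deninger, Determinants on von Neumann algebras, Mahler measures and Ljapunov exponents. J. Reine Angew. Math. 651 (2011).
\bibitem[DV]{DV} L.~Di Vizio, Arithmetic theory of $q$-difference equations ($G_q$-functions and $q$-difference modules of type $G$, global $q$-Gevrey series). arXiv:0902.4169.
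\bibitem[EV]{EV} P.~Etingof, A.~Varchenko, $p$-curvature of periodic pencils of flat connections. arXiv:2401.05652.
\bibitem[EW]{EW} G.~Everest, T.~Ward, Heights of polynomials and entropy in algebraic dynamics. Springer, 1999.
\bibitem[G]{G} S.~Garoufalidis, On the characteristic and deformation varieties of a knot. Geom. Topol. Monogr. 7 (2004).
\bibitem[GL]{GL} S.~Garoufalidis, T.~T.~Q.~L\^e, The colored Jones function is $q$-holonomic. Geom. Topol. 9 (2005).
\bibitem[Ka]{Ka} H.~Kammeyer, A counterexample to the determinant approximation conjecture. arXiv:2609.15567.
\bibitem[KS]{KS} P.~Koroteev, A.~Smirnov, On the quantum K-theory of quiver varieties at roots of unity. arXiv:2412.19383.
\bibitem[Li]{Li} H.~Li, Compact group automorphisms, addition formulas and Fuglede--Kadison determinants. Ann. of Math. 176 (2012).
\bibitem[LT]{LT} H.~Li, A.~Thom, Entropy, determinants, and $L^2$-torsion. J. Amer. Math. Soc. 27 (2014).
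\bibitem[LS]{LS} D.~Lind, K.~Schmidt, A survey of algebraic actions of the discrete Heisenberg group. Russian Math. Surveys 70 (2015).
\bibitem[LSW]{LSW} D.~Lind, K.~Schmidt, T.~Ward, Mahler measure and entropy for commuting automorphisms of compact groups. Invent. Math. 101 (1990).
\bibitem[Lo]{Lo} J.~H.~Loxton, On the maximum modulus of cyclotomic integers. Acta Arith. 22 (1972).
\bibitem[Lu]{Lu} W.~L\"uck, Lehmer's problem for arbitrary groups. J. Topol. Anal. 14 (2022).
\bibitem[MR]{MR} J.~C.~McConnell, J.~C.~Robson, Noncommutative Noetherian rings. Amer. Math. Soc., 2001.
\bibitem[P]{P} K.~Purbhoo, A Nullstellensatz for amoebas. Duke Math. J. 141 (2008).
\bibitem[Q]{Q} D.~Quillen, Higher algebraic $K$-theory I. Lecture Notes in Math. 341 (1973).
\bibitem[RS]{RS} C.~Reutenauer, M.-P.~Sch\"utzenberger, A formula for the determinant of a sum of matrices. Lett. Math. Phys. 13 (1987).
\bibitem[Sm]{Sm} C.~J.~Smyth, A Kronecker-type theorem for complex polynomials in several variables. Canad. Math. Bull. 24 (1981).
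\bibitem[T]{T} A.~T.~Tran, On the AJ conjecture for cables of the figure eight knot. arXiv:1405.4055.
\end{thebibliography}
\end{document}
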